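\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\bh}{\mathbf{h}}
\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{re}[teo]{Remark}

\begin{document}

\title[Generic transversality and the distance of attractors]{Generic transversality and the distance of attractors under perturbations of the domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the equation $u_t=\Delta u+f(u)$ with Dirichlet conditions in a bounded domain of $\R^d$, $d\geq2$, for a fixed analytic dissipative nonlinearity. We prove that it is Morse--Smale for an open and dense set of domains, and that it is enough to move an arbitrarily small piece of the boundary. We deduce that, near a generic domain, the attractor is a Lipschitz function of the domain, as the resolvent operators are. No spectral gap or inertial manifold is needed.
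\end{abstract}

\maketitle

\section{Introduction}

A basic aim of the perturbation theory of parabolic equations is to show that the asymptotic dynamics survives a change of the domain, and to measure how much it moves. Arrieta and Santamar\'ia \cite{AS1} bounded the distance of the inertial manifolds of two equations by $C(\tau|\log\tau|+\rho)$, where $\tau$ is the distance of the resolvents and $\rho$ that of the nonlinearities. In \cite{AS2} they derived from this a nearly linear rate for the attractors in thin domains, improving on Hale and Raugel \cite{HR}. Their argument uses two properties of the limit equation: its spectrum has large gaps, and it is Morse--Smale. Both are available because that equation is one-dimensional. In particular, the stable and unstable manifolds of hyperbolic equilibria are then automatically transversal \cite{An,He2}.

In higher dimensions neither property can be taken for granted. Arrieta, Carvalho and Takaessu \cite{ACT} dispensed with the gaps and obtained every H\"older exponent below one. But the Morse--Smale property remains a hypothesis there, as it does in the theory of structural stability \cite{HMO}, and it can fail \cite{Po}. Brunovsk\'y and Pol\'a\v{c}ik \cite{BP} proved that it holds for a generic nonlinearity $f(x,u)$; see also \cite{BJR}. Their perturbations are localized in $(x,u)$, so they destroy the homogeneity of the equation. For a given model, such as the Allen--Cahn equation, the natural parameter is the domain. Saut and Temam \cite{ST} and Henry \cite{He3} showed that the equilibria are hyperbolic in a generic domain. To our knowledge, the corresponding question for transversality has remained open in every dimension $d\geq2$.

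We answer it for analytic nonlinearities and Dirichlet conditions (Theorem \ref{generic}). Together with a linear estimate on the distance of attractors (Theorem \ref{rate}), this gives a perturbation theory for generic domains with no assumption on the spectrum or on the dynamics.

The difficulty is that the domain does not depend on time. A connecting orbit $u$ is not transversal when the adjoint variational equation has a nonzero bounded solution $\psi$. To first order, a displacement of the boundary is felt only through the function $\int_\R\partial_\nu\psi\,\partial_\nu u\,dt$ on the boundary, and unique continuation does not prevent this integral from vanishing. We therefore consider the whole sequence
$$m_j=\int_\R\partial_\nu\psi\;\partial_t^j\partial_\nu u\,dt,\qquad j\geq0 .$$
We show that if $m_j$ vanishes and $m_{j+1}$ does not, the domain is subject to infinitely many independent conditions. Hence, outside a meagre set of domains, a nontransversal orbit would have $m_j=0$ for all $j$, and analyticity in time forbids this. The use of infinite codimension and of rapidly oscillating displacements is due to Henry \cite{He3}. The functional approach to transversality is that of \cite{BP}, and analyticity in time was used in a transversality problem in \cite{BR}. The new ingredients are the induction on $j$ and the computation of symbols that drives it.

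The paper is organized as follows.

Section \ref{setting} contains the hypotheses and the statements.

Section \ref{linear} studies the functions $m_j$ and their response to a displacement of the boundary.

Section \ref{existence} proves that Morse--Smale domains are dense.

Section \ref{distance} proves that they form an open set and estimates the distance of the attractors.

Section \ref{comments} discusses the role of the hypotheses.

\section{Setting of the problem and main results}\label{setting}

Let $\Omega\subset\R^d$, $d\geq2$, be a bounded connected open set with $C^\infty$ boundary and outer normal $\nu$. We consider
\begin{equation}\label{P}
u_t=\Delta u+f(u)\ \hbox{ in }\Omega,\qquad u=0\ \hbox{ on }\partial\Omega,
\end{equation}
under the following hypotheses.

\medskip
\noindent{\bf (H1).} {\sl The function $f:\R\to\R$ is real analytic.}

\medskip
\noindent{\bf (H2).} {\sl There is $R>0$ such that $sf(s)<0$ for $|s|\geq R$.}
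\medskip

A \emph{complete solution} is a bounded solution defined for all $t\in\R$. Complete solutions satisfy $|u|\leq R$, and their values form the global attractor, a compact subset of $H^1_0(\Omega)$. An equilibrium $e$ is \emph{hyperbolic} if $\Delta+f'(e)$, with Dirichlet conditions, has trivial kernel. The equation is a gradient system. So, if all equilibria are hyperbolic, they are finite in number, and every other complete solution is a \emph{connecting orbit} between two different ones. We call $\Omega$ a \emph{Morse--Smale domain} if the equilibria are hyperbolic and their stable and unstable manifolds intersect transversally.

The intersection along a connecting orbit $u$ is transversal if and only if
\begin{equation}\label{adj}
-\psi_t=\Delta\psi+f'(u)\psi\ \hbox{ in }\R\times\Omega,\qquad \psi=0\ \hbox{ on }\R\times\partial\Omega,
\end{equation}
has no nonzero solution bounded in $L^2(\Omega)$; see \cite{BP}. When $u$ is an equilibrium, the same condition expresses hyperbolicity. Thus $\Omega$ is Morse--Smale if and only if
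\begin{equation}\label{T}
\hbox{for every complete solution $u$, \eqref{adj} has no nonzero bounded solution.}
\end{equation}

Fix an open set $B\subset\R^d$ that meets $\partial\Omega$. It may be $\R^d$ or a small ball. Let $\Theta$ be the set of $C^\infty$ embeddings $\theta:\overline\Omega\to\R^d$ that equal the identity outside $B$. With the $C^\infty$ topology, it is a separable metrizable Baire space. Our main result is the following.

\begin{teo}\label{generic}
Assume {\bf (H1)} and {\bf (H2)}. The set of $\theta\in\Theta$ for which $\theta(\Omega)$ is a Morse--Smale domain is open and dense in $\Theta$.
\end{teo}

To compare different domains, we transport a function $w$ on $\theta(\Omega)$ to $w\circ\theta$. We write $\mathcal A_\theta\subset H^1_0(\Omega)$ for the transported attractor of $\theta(\Omega)$, and $\operatorname{dist}$ for the symmetric Hausdorff distance in $H^1_0(\Omega)$. In the next statement the maps $\theta$ need only be Lipschitz.

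\begin{teo}\label{rate}
Let $f\in C^2$ satisfy {\bf (H2)} and let $\Omega$ be a Morse--Smale domain. There are $\delta_0,C>0$ such that, if $\theta$ and $\tilde\theta$ are within $\delta_0$ of the identity in $W^{1,\infty}(\Omega;\R^d)$, then $\theta(\Omega)$ is Morse--Smale and
\begin{equation}\label{main-est}
\operatorname{dist}(\mathcal A_\theta,\mathcal A_{\tilde\theta})\leq C\|\theta-\tilde\theta\|_{W^{1,\infty}} .
\end{equation}
Moreover, every transported complete solution of either problem stays, for all $t\in\R$, within $C\|\theta-\tilde\theta\|_{W^{1,\infty}}$ of one of the other problem.
\end{teo}

Since smooth embeddings are dense among those of class $C^m$, the two theorems give:

\begin{cor}\label{both}
Assume {\bf (H1)} and {\bf (H2)}, and let $1\leq m\leq\infty$. There is an open and dense set of $C^m$ embeddings $\theta$ of $\overline\Omega$ on which $\theta(\Omega)$ is Morse--Smale and $\theta\mapsto\mathcal A_\theta$ is locally Lipschitz for the $W^{1,\infty}$ norm.
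\end{cor}

\begin{re}
The nonlinearity is never perturbed. The results apply, for instance, to $f(u)=\lambda(u-u^3)$ for each $\lambda>0$, and to every polynomial of odd degree with negative leading coefficient, in every dimension.
\end{re}

\section{Linear analysis and boundary behavior}\label{linear}

In this section $\Sigma$ is a nonempty relatively open subset of $\partial\Omega$, $u$ is a connecting orbit from a hyperbolic equilibrium $e_-$ to a hyperbolic equilibrium $e_+$, and $\psi\neq0$ is a bounded solution of \eqref{adj}. We set
$$V=f'(u),\qquad L=\partial_t-\Delta-V,\qquad L^*=-\partial_t-\Delta-V .$$
Choose $\mu>0$ so that the spectra of $\Delta+f'(e_\pm)$ avoid $[-3\mu,3\mu]$. Choose a smooth function $\chi(t)$ equal to $0$ for $t\leq0$ and to $1$ for $t\geq1$, and put $\bar u=\chi e_++(1-\chi)e_-$. For integers $k\geq0$ we use the separable Hilbert spaces
\begin{align*}
\mathcal Y_k&=\{w:\ \cosh(\mu t)\,\partial_t^i\partial_x^\beta w\in L^2(\R\times\Omega)\ \hbox{ for }2i+|\beta|\leq2k\},\\
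\mathcal X_k&=\{w\in\mathcal Y_{k+1}:\ w=0\hbox{ on }\R\times\partial\Omega\}.
\end{align*}

We recall the following consequences of hyperbolicity. The function $u-\bar u$ and the bounded solutions of $Lv=0$ and $L^*\psi=0$ with zero boundary values are smooth up to the boundary. They are $O(e^{-2\mu|t|})$ together with all their derivatives. The operators $L,L^*:\mathcal X_k\to\mathcal Y_k$ are Fredholm, and the range of $L$ consists of the functions orthogonal in $L^2(\R\times\Omega)$ to the bounded solutions of \eqref{adj}. For $k=0$ see \cite{BP,RS}; the weight only shifts the limiting spectra by $\pm\mu$. The general case follows by parabolic regularity \cite{LM}.

On $\R\times\partial\Omega$ put $a=\partial_\nu u$, $a_j=\partial_t^ja$ and $b=\partial_\nu\psi$. Define on $\partial\Omega$
\begin{equation}\label{moments}
m_j=\int_\R a_j\,b\,dt,\qquad S_j=\int_\R da_j\odot db\,dt .
\end{equation}
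Here $d$ is the differential along $\partial\Omega$, and $\alpha\odot\beta=\frac12(\alpha\otimes\beta+\beta\otimes\alpha)$. We denote by $\gamma$ the metric of $\partial\Omega$, which we use to identify vectors and covectors, and by $S^\circ$ the trace-free part of a symmetric tensor $S$.

\begin{lem}\label{nonzero}
There is $j\geq0$ such that $m_j\not\equiv0$ on $\Sigma$.
\end{lem}

\begin{proof}
Consider \eqref{P} in a fractional power space of $L^p(\Omega)$ embedded in $C^1(\overline\Omega)$. By {\bf (H1)}, the solution is an analytic function of the initial value and of $t>0$ \cite[Section 3.4]{He1}. The attractor is compact in this space, so there is $\varrho>0$ such that $\|\partial_t^ju(t)\|_{C^1}\leq Cj!\varrho^{-j}$ for all $t$ and $j$. Hence, for each $x\in\Sigma$, the function
$$c(s)=\int_\R b(t,x)\,a(t+s,x)\,dt$$
is real analytic, and $c^{(j)}(0)=m_j(x)$.

Suppose all the $m_j$ vanish on $\Sigma$. Then $c'\equiv0$, so the product of the Fourier transforms of $b(-\,\cdot,x)$ and $a_1(\cdot,x)$ is zero. Both functions decay exponentially, so their transforms are analytic, and one of them vanishes identically. Thus $\Sigma$ is the union of the two relatively closed sets $\{x:b(\cdot,x)\equiv0\}$ and $\{x:a_1(\cdot,x)\equiv0\}$. One of them contains a nonempty open set $\Sigma'$, and then $\psi$ or $u_t$ has zero Cauchy data on $\R\times\Sigma'$. A solution of $\pm z_t=\Delta z+Vz$ with bounded $V$ and with this property is zero \cite{SS}. This contradicts $\psi\neq0$ and $u_t\neq0$.
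\end{proof}

We now introduce the linear problem produced by a normal displacement $h\in C_c^\infty(\Sigma)$ of the boundary. Let $v_\pm$ solve $\Delta v_\pm+f'(e_\pm)v_\pm=0$ with $v_\pm=-h\,\partial_\nu e_\pm$ on $\partial\Omega$, and put $\bar v=\chi v_++(1-\chi)v_-$. A \emph{variation for $h$} is a pair $(v,\varphi)$ with $v-\bar v\in\mathcal Y_1$, $\varphi\in\mathcal Y_1$ and
\begin{equation}\label{variation}
\begin{aligned}
Lv&=0, & L^*\varphi&=f''(u)\psi\,v &&\hbox{in }\R\times\Omega,\\
v&=-ha, & \varphi&=-hb &&\hbox{on }\R\times\partial\Omega .
\end{aligned}
\end{equation}
Variations are smooth, by parabolic regularity. Let $\kappa$ be the sum of the principal curvatures of $\partial\Omega$. With each variation we associate
\begin{equation}\label{dots}
\begin{aligned}
\dot a&=\partial_\nu v-(\kappa a+f(0))h, & \dot m_j&=\int_\R(b\,\partial_t^j\dot a+a_j\dot b)\,dt,\\
\dot b&=\partial_\nu\varphi-\kappa bh, & \dot S_j&=\int_\R(d\partial_t^j\dot a\odot db+da_j\odot d\dot b)\,dt .
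\end{aligned}
\end{equation}
In Section \ref{existence} these will be the derivatives of $a$, $b$, $m_j$ and $S_j$.

Let $K$ be the harmonic extension from $\partial\Omega$ to $\Omega$, and let $\mathcal D$ be the inverse of $\Delta$ with Dirichlet conditions. Green's formula gives $\partial_\nu\mathcal D=K^*$. The operators
$$\Lambda=\partial_\nu K,\qquad \Gamma=K^*K$$
are classical pseudodifferential operators on $\partial\Omega$ of orders $1$ and $-1$, with principal symbols $|\xi|$ and $1/(2|\xi|)$; see \cite{BdM} and \cite[Chapter 7]{Ta}. We write $\|\cdot\|_s$ for the norm of $H^s(\partial\Omega)$.

\begin{lem}\label{expansion}
The variations for $h=0$ form a space of finite dimension. On the space of those $h$ that admit a variation, one can choose a variation depending linearly on $h$ such that
\begin{align}
\partial_\nu v&=-\Lambda(ha)-\Gamma\big(h(a_t-f'(0)a)\big)+r_1,\label{expv}\\
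\partial_\nu\varphi&=-\Lambda(hb)+\Gamma\big(h(b_t+f'(0)b)\big)+r_2,\label{expphi}
\end{align}
where $\|\partial_t^ir_1(t)\|_{7/2}+e^{\mu|t|}\|r_2(t)\|_{7/2}\leq C_i\|h\|_{3/2}$ for all $i\geq0$ and $t\in\R$.
\end{lem}

\begin{proof}
Put $z=v-\bar v+K(h(a-\partial_\nu\bar u))$ and $z^*=\varphi+K(hb)$. Then \eqref{variation} is equivalent to a system
$$Lz=g_1,\qquad L^*z^*-f''(u)\psi z=g_2,\qquad z,z^*\in\mathcal X_0 .$$
The functions $g_1,g_2$ depend linearly on $h$, and each of their time derivatives is bounded in $\mathcal Y_0$ by a multiple of $\|h\|_{3/2}$. The system is triangular with Fredholm diagonal, so it is Fredholm. We choose the solution orthogonal to its kernel, which is bounded in $\mathcal X_0^2$ by $C\|h\|_{3/2}$. Differentiating in $t$, and using inductively the estimate $\|z\|_{\mathcal X_0}\leq C(\|Lz\|_{\mathcal Y_0}+\|z\|_{\mathcal Y_0})$ and its analogue for $L^*$, we get the same bound for each time derivative. Therefore
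$$\|\partial_t^iv(t)\|_{H^2(\Omega)}+e^{\mu|t|}\|\partial_t^i\varphi(t)\|_{H^2(\Omega)}\leq C_i\|h\|_{3/2}.$$

At each time, \eqref{variation} gives
$$v+K(ha)=\mathcal D(\partial_t-V)v,\qquad \varphi+K(hb)=-\mathcal D\big((\partial_t+V)\varphi+f''(u)\psi v\big).$$
So the left sides obey the same bounds in $H^4(\Omega)$, and
$$\partial_\nu v=-\Lambda(ha)+K^*(\partial_t-V)v,\quad \partial_\nu\varphi=-\Lambda(hb)-K^*\big((\partial_t+V)\varphi+f''(u)\psi v\big).$$
Since $K^*$ maps $H^3(\Omega)$ into $H^{7/2}(\partial\Omega)$, we may replace $v$ and $\varphi$ on the right by $-K(ha)$ and $-K(hb)$, with errors of the stated size.

Finally, let $q\in C^\infty(\overline\Omega)$ vanish on $\partial\Omega$. Then $qKg$ vanishes on $\partial\Omega$ and its Laplacian is $2\nabla q\cdot\nabla Kg+(\Delta q)Kg$. Hence
$$\|qKg\|_{H^3(\Omega)}\leq C\|q\|_{C^3}\|g\|_{3/2}.$$
This applies to $q=V-f'(0)$, to $q=f''(u)\psi$, and to their time derivatives. The corresponding terms are therefore errors too, and \eqref{expv} and \eqref{expphi} follow.
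\end{proof}

\begin{lem}\label{symbol}
Let $P$ be a classical pseudodifferential operator of order $q$ on $\partial\Omega$, from functions to sections of a vector bundle. Suppose there is a subspace of finite codimension in $C_c^\infty(\Sigma)$ on which
$$\|\eta Ph\|_{5/2-q}\leq C_\eta\|h\|_{3/2}\qquad\hbox{for every }\eta\in C_c^\infty(\Sigma).$$
Then the principal symbol of $P$ vanishes over $\Sigma$.
\end{lem}

\begin{proof}
The inequality extends to the closure of the subspace in $H^{3/2}$, which has finite codimension in the closure of $C_c^\infty(\Sigma)$. So $\eta P\eta:H^{3/2}\to H^{3/2-q}$ is compact. Apply it, in local coordinates, to $\lambda^{-3/2}e^{i\lambda x\cdot\xi}\zeta(x)$, where $\zeta$ is a cutoff function. These functions tend weakly to zero in $H^{3/2}$ as $\lambda\to\infty$, so their images tend to zero in norm. This forces the principal symbol of $\eta P\eta$ to vanish at $(x,\xi)$ wherever $\zeta(x)\neq0$.
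\end{proof}

We say that a linear condition on variations is \emph{almost always solvable} if every $h$ in some subspace of finite codimension in $C_c^\infty(\Sigma)$ admits a variation that satisfies it. The next proposition is the central step.

\begin{prop}\label{key}
Assume that $m_j\equiv0$ and $m_{j+1}\not\equiv0$ on $\Sigma$. Then at least one of the following holds.
\begin{enumerate}
\item[(I)] The condition ``$\dot m_j=0$ on $\Sigma$'' is not almost always solvable.
\item[(II)] We have $S_j^\circ\equiv0$ on $\Sigma$, and for no smooth tensor field $T$ is the condition ``$(\dot S_j)^\circ=hT$ on $\Sigma$'' almost always solvable.
\end{enumerate}
\end{prop}

\begin{proof}
Two variations for the same $h$ differ by an element of a fixed space of finite dimension. So, if one of these conditions is almost always solvable, the variation of Lemma \ref{expansion} satisfies it for all $h$ in a smaller subspace of finite codimension. We use that variation. We write $O_s$ for a term bounded in $H^s(\partial\Omega)$ by $C\|h\|_{3/2}$, and $\hat\xi=\xi/|\xi|$. All the time integrals below converge, also as integrals of pseudodifferential operators, because $b$ decays exponentially.

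\smallskip
\emph{Step 1.} Suppose that (I) fails. By \eqref{dots} and Lemma \ref{expansion},
\begin{align*}
\dot m_j={}&-\int_\R\big(b\Lambda(a_jh)+a_j\Lambda(bh)\big)dt-\int_\R\big(b\Gamma(a_{j+1}h)-a_j\Gamma(b_th)\big)dt\\
&+f'(0)\int_\R\big(b\Gamma(a_jh)+a_j\Gamma(bh)\big)dt+ch+O_{7/2},
\end{align*}
where $c=-2\kappa m_j-\delta_{j0}f(0)\int_\R b\,dt$ is a smooth function. In the first integral we use the operator identity
$$b\Lambda a_j+a_j\Lambda b=a_jb\,\Lambda+\Lambda\,a_jb-[[\Lambda,a_j],b].$$
The first two terms integrate to $m_j\Lambda h+\Lambda(m_jh)$. This is zero on $\Sigma$, since $m_j=0$ on $\Sigma$ and $h$ is supported there. The double commutator has order $-1$, with principal symbol
$$-(\partial_\xi^2|\xi|)(da_j,db)=-|\xi|^{-1}\big(da_j\cdot db-(\hat\xi\cdot da_j)(\hat\xi\cdot db)\big).$$
Since $\int a_jb_t\,dt=-m_{j+1}$, the second integral has principal symbol $m_{j+1}/|\xi|$. The third has principal symbol $m_j/|\xi|$, which is zero over $\Sigma$. Hence $\dot m_j=ch+Ph+O_{7/2}$ on $\Sigma$, where $P$ has order $-1$ and its principal symbol over $\Sigma$ is
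$$-|\xi|^{-1}\big(m_{j+1}+\tr S_j-S_j(\hat\xi,\hat\xi)\big).$$
Lemma \ref{symbol} with $q=0$ shows that $c=0$ on $\Sigma$. A second application, with $q=-1$, gives
\begin{equation}\label{isotropy}
S_j(\hat\xi,\hat\xi)=m_{j+1}+\tr S_j\qquad\hbox{on $\Sigma$, for every unit vector }\hat\xi .
\end{equation}
If $d=2$, this says that $m_{j+1}=0$ on $\Sigma$, contrary to the assumption. So $d\geq3$, and \eqref{isotropy} means that
$$S_j=\sigma\gamma\ \hbox{ on }\Sigma,\qquad \sigma=-\frac{m_{j+1}}{d-2}\not\equiv0 .$$
In particular $S_j^\circ\equiv0$ on $\Sigma$.

\smallskip
\emph{Step 2.} We now prove the rest of (II). Lemma \ref{expansion} gives
\begin{align*}
\partial_t^j\dot a&=-a_j(\Lambda h+\kappa h)-[\Lambda,a_j]h-\delta_{j0}f(0)h+O_{5/2},\\
\dot b&=-b(\Lambda h+\kappa h)-[\Lambda,b]h+e^{-\mu|t|}O_{5/2},
\end{align*}
uniformly in $t$. Consequently
\begin{align*}
\dot S_j={}&-2(\Lambda h)S_j-d(\Lambda h+\kappa h)\odot dm_j-\delta_{j0}f(0)\,dh\odot\int_\R db\,dt\\
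&-\int_\R\Big(d([\Lambda,a_j]h)\odot db+d([\Lambda,b]h)\odot da_j\Big)dt+O_{3/2}.
\end{align*}
The term containing $dm_j$ vanishes on $\Sigma$. The other explicit terms define an operator of order one. The term containing $f(0)$ has purely imaginary symbol. The principal symbol of $[\Lambda,b]$ is $-i\hat\xi\cdot db$, and similarly for $a_j$. So the real part of the principal symbol over $\Sigma$ is
$$-2|\xi|S_j-2\,\xi\odot S_j(\hat\xi,\cdot)=-2\sigma|\xi|\,(\gamma+\hat\xi\otimes\hat\xi).$$
Its trace-free part is nonzero wherever $\sigma\neq0$, because $\partial\Omega$ has dimension at least two. Since $hT=O_{3/2}$, Lemma \ref{symbol} with $q=1$ shows that the condition in (II) is not almost always solvable.
\end{proof}

\section{Existence of Morse--Smale domains}\label{existence}

Let $\Sigma=B\cap\partial\Omega$, and let $\Theta^r$ be defined like $\Theta$ but with embeddings of class $C^r$. An \emph{admissible direction} is a smooth vector field on $\overline\Omega$ that vanishes outside $B$. The following is a local form of the transversality theorem of \cite[Chapter 5]{He3}.

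\begin{lem}\label{sard}
Let $Z,W$ be Banach spaces and $\theta_0\in\Theta$. Let $\mathcal H$ be a $C^\infty$ map from a neighborhood of $(\theta_0,z_0)$ in $\Theta^r\times Z$ into $W$, with $\mathcal H(\theta_0,z_0)=0$. Assume that $T=D_z\mathcal H(\theta_0,z_0)$ has closed range and a kernel of finite dimension $n$. Let $Q\subset W/TZ$ be the image of the admissible directions under $D_\theta\mathcal H(\theta_0,z_0)$. There is a neighborhood $N$ of $(\theta_0,z_0)$ with the following properties.
\begin{enumerate}
\item[(a)] If $T$ is Fredholm and $Q=W/TZ$, the set of $\theta\in\Theta$ for which $\mathcal H$ has a zero $(\theta,z)\in N$ with $D_z\mathcal H$ not onto is nowhere dense in $\Theta$.
\item[(b)] If $\dim Q=\infty$, the set of $\theta\in\Theta$ for which $\mathcal H$ has a zero $(\theta,z)\in N$ is nowhere dense in $\Theta$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $z=y+z'$, with $y\in\ker T$ and $z'$ in a closed complement. As $T$ is bounded below on that complement, any two zeros near $(\theta_0,z_0)$ satisfy
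$$\|z'-\tilde z'\|\leq C(|y-\tilde y|+\|\theta-\tilde\theta\|_{C^r}).$$
Take for $N$ a sufficiently small closed ball. A sequence of zeros in $N$ whose first components converge then has a convergent subsequence. So the sets in (a) and (b) are closed, and we must show that their interiors are empty. Fix $\theta$ in one of them, and consider $\theta_s=\theta+\sum_{i=1}^l s_i\bh_i$ for small $s\in\R^l$.

In case (a), choose admissible $\bh_i$ whose images span $W/TZ$. The zeros of $(s,z)\mapsto\mathcal H(\theta_s,z)$ near $(0,z_0)$ form a smooth manifold of finite dimension. The points where $D_z\mathcal H$ is not onto are the critical points of its projection onto $s$. By Sard's theorem, the corresponding values of $s$ form a null set.

In case (b), choose $l=n+1$ admissible $\bh_i$ with linearly independent images in $W/TZ$. The derivative with respect to $(s,z')$ is then bounded below, so two zeros $(s,z)$ and $(\tilde s,\tilde z)$ satisfy $|s-\tilde s|\leq C|y-\tilde y|$. The values of $s$ for which there is a zero thus form a Lipschitz image of a subset of $\R^n$, which is a null set in $\R^{n+1}$.
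\end{proof}

We transport the equations to $\Omega$ by means of $\Delta_\theta w=(\Delta(w\circ\theta^{-1}))\circ\theta$. The coefficients of $\Delta_\theta$ are smooth functions of $\theta\in\Theta^r$ with values in $C^{r-2}$. Normal derivatives and the metric of the boundary are transported in the same way. When checking the hypotheses of Lemma \ref{sard} we may assume $\theta_0=\id$, replacing $\Omega$ and $\Sigma$ by their images under $\theta_0$. For $h\in C_c^\infty(\Sigma)$ we then choose, linearly in $h$, an admissible direction $\bh$ that equals $h\nu$ on $\partial\Omega$.

We use the following rules, which are instances of the chain rule \cite[Chapter 2]{He3}. Let $\theta$ move in the direction $\bh$, let a transported function $w$ with zero boundary values move in the direction $\dot w$, and put $v=\dot w-\bh\cdot\nabla w$. Then $v=-h\partial_\nu w$ on $\partial\Omega$. If $w$ solves one of our equations, the derivative of the transported equation is the linearized equation applied to $v$. The derivative of the transported $\partial_\nu w$ is
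\begin{equation}\label{normal}
\partial_\nu v+h\,D^2w(\nu,\nu)=\partial_\nu v+h(\Delta w-\kappa\,\partial_\nu w).
\end{equation}
The variation of $\nu$ does not appear here, because it is tangent while $\nabla w$ is normal.

The next result is known \cite{ST,He3}. We include a proof for perturbations confined to $B$.

\begin{prop}\label{equilibria}
The set of $\theta\in\Theta$ for which all equilibria are hyperbolic is open and dense. Near each of its points the equilibria form finitely many smooth branches $e_i(\theta)$.
\end{prop}

\begin{proof}
The equilibria are bounded by $R$. Openness and the last assertion therefore follow from elliptic estimates and the implicit function theorem.

For density, consider the smooth map $\mathcal E(\theta,e)=\Delta_\theta e+f(e)$ from $\Theta^r\times(H^{k+2}\cap H_0^1)$ to $H^k$, with $k>d/2$ and $r=k+3$. Let $(\id,e)$ be a zero. If $\phi$ is in the kernel of $\Delta+f'(e)$, Green's formula gives
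$$\int_\Omega\phi\,D_\theta\mathcal E\,\bh=\int_{\partial\Omega}h\,\partial_\nu e\,\partial_\nu\phi .$$
By unique continuation, $\partial_\nu\phi$ does not vanish on any open part of $\partial\Omega$ unless $\phi=0$. So Lemma \ref{sard}(a) applies if $\partial_\nu e\not\equiv0$ on $\Sigma$.

Suppose that $\partial_\nu e\equiv0$ on $\Sigma$ and $f(0)\neq0$. Take $\mathcal H=(\mathcal E,\partial_\nu e|_\Sigma)$, with the second component in $C_b(\Sigma)$. If $D\mathcal H(\bh,\dot e)=0$, then $v=\dot e-\bh\cdot\nabla e$ vanishes on $\partial\Omega$, so it lies in the kernel of $\Delta+f'(e)$. Also $f(0)h=\partial_\nu v$ on $\Sigma$, by \eqref{normal}. Such $h$ form a space of finite dimension, so Lemma \ref{sard}(b) applies.

If $\partial_\nu e\equiv0$ on $\Sigma$ and $f(0)=0$, then $e=0$ by unique continuation. This equilibrium is hyperbolic unless $f'(0)$ is a Dirichlet eigenvalue of $-\Delta$. A small outward displacement of $\Sigma$ strictly decreases every eigenvalue, so the exceptional $\theta$ form a closed nowhere dense set.

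By separability, countably many of the neighborhoods given by Lemma \ref{sard} cover the zeros of each of the first two types. Hence the $\theta$ with a nonhyperbolic equilibrium form a meagre set.
\end{proof}

\begin{proof}[Proof of the density in Theorem \ref{generic}]
By Proposition \ref{equilibria}, it is enough to work in a small open set $\mathcal U\subset\Theta$ where the equilibria are hyperbolic and form finitely many smooth branches. We may use the same $\mu$ throughout $\mathcal U$. Fix two different branches $e_\pm(\theta)$. We show that the set of $\theta\in\mathcal U$ with a nontransversal orbit from $e_-$ to $e_+$ is meagre. The density then follows from Baire's theorem.

Put $\bar u_\theta=\chi e_+(\theta)+(1-\chi)e_-(\theta)$ and $u=\bar u_\theta+w$, and define
$$\mathcal G(\theta,w)=u_t-\Delta_\theta u-f(u),\qquad \mathcal G^*(\theta,w,\psi)=-\psi_t-\Delta_\theta\psi-f'(u)\psi .$$
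For large $k$ the space $\mathcal Y_k$ is a Banach algebra of bounded functions. With $r=2k+3$, the maps $\mathcal G$ and $\mathcal G^*$ are smooth from $\theta\in\Theta^r$ and $w,\psi\in\mathcal X_k$ into $\mathcal Y_k$. For each $j$, if $k=k(j)$ is large enough, the transported $m_j|_\Sigma$ and $S_j^\circ|_\Sigma$ are also smooth functions of $(\theta,w,\psi)$, with values in spaces of bounded continuous functions and tensors. Every orbit from $e_-$ to $e_+$ gives a zero of $\mathcal G$ for every $k$, and it is transversal exactly when $D_w\mathcal G$ is onto.

Consider a nontransversal orbit, and normalize $\theta=\id$. Given directions $(\bh,\dot w,\dot\psi)$, let $\dot u$ be the resulting derivative of $u$, and put
$$v=\dot u-\bh\cdot\nabla u,\qquad \varphi=\dot\psi-\bh\cdot\nabla\psi .$$
Then $v-\bar v$ and $\varphi$ belong to $\mathcal Y_1$, their boundary values are those required in \eqref{variation}, and
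$$D\mathcal G=Lv,\qquad D\mathcal G^*=L^*\varphi-f''(u)\psi v .$$
Thus $(v,\varphi)$ is a variation for $h$ whenever both derivatives vanish. On the boundary we have $\Delta u=-f(0)$ and $\Delta\psi=0$. So, by \eqref{normal}, the derivatives of $a$, $b$, $m_j$ and $S_j$ are given by \eqref{dots}. The derivative of the metric $\gamma$ is $2h$ times the second fundamental form. Hence the derivative of $S_j^\circ$ is $(\dot S_j)^\circ-hT$ for a smooth tensor field $T$. There are two cases.

\smallskip
\emph{Case 1: $m_0\not\equiv0$ on $\Sigma$ for every nonzero bounded solution $\psi$ of \eqref{adj}.} Green's formula gives
$$\int_{\R\times\Omega}\psi\,Lv=\int_{\R\times\partial\Omega}v\,b=-\int_{\partial\Omega}h\,m_0 .$$
So no nonzero $\psi$ annihilates all the vectors $D_\theta\mathcal G\,\bh$, and Lemma \ref{sard}(a) applies to $\mathcal G$.

\smallskip
\emph{Case 2: $m_0\equiv0$ on $\Sigma$ for some $\psi\neq0$.} By Lemma \ref{nonzero}, there is $j$ with $m_j\equiv0$ and $m_{j+1}\not\equiv0$ on $\Sigma$. According to whether (I) or (II) holds in Proposition \ref{key}, take
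$$\mathcal H=(\mathcal G,\mathcal G^*,m_j|_\Sigma)\qquad\hbox{or}\qquad\mathcal H=(\mathcal G,\mathcal G^*,S_j^\circ|_\Sigma),$$
with $z=(w,\psi)\in\mathcal X_{k(j)}^2$. Our point is a zero of $\mathcal H$. The derivative of $(\mathcal G,\mathcal G^*)$ with respect to $z$ is Fredholm, so $D_z\mathcal H$ has closed range and a kernel of finite dimension.

Suppose that the space $Q$ of Lemma \ref{sard} had finite dimension. Then, for every $h$ in a subspace of finite codimension, there would be $\dot z$ with $D\mathcal H(\bh,\dot z)=0$. The condition in (I) or (II) would be almost always solvable, which is false. Hence Lemma \ref{sard}(b) applies.

\smallskip
Every nontransversal orbit therefore gives a zero of one of countably many maps, at which Lemma \ref{sard} applies. For each map, these zeros are covered by countably many of the neighborhoods $N$, by separability. The corresponding $\theta$ lie in a countable union of nowhere dense sets.
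\end{proof}

\section{Rate of convergence of the attractors}\label{distance}

We now prove Theorem \ref{rate}, which includes the openness in Theorem \ref{generic}. We modify $f$ outside $[-R,R]$ so that $f$, $f'$ and $f''$ are bounded and {\bf (H2)} still holds. Testing the equation with $(\pm u-R)_+$ shows that the complete solutions do not change.

Put $X=L^2(\Omega)$, $Y=H_0^1(\Omega)$ and $F(p)=f\circ p$. With $q=\max\{d,3\}$, the H\"older and Sobolev inequalities give
$$\|(f'(p)-f'(\tilde p))v\|_X\leq C\|p-\tilde p\|_X^{2/q}\|v\|_Y .$$
So $F:Y\to X$ is bounded and Lipschitz, and its derivative is uniformly continuous. We write $C_b(Z)$ and $C^\beta(Z)$ for the bounded continuous and the bounded H\"older functions from $\R$ to a space $Z$.

A map $\theta$ close to the identity in $W^{1,\infty}$ is bi-Lipschitz. The transported equation is $u_t+A_\theta u=F(u)$. Here $A_\theta$ is the self-adjoint operator in $L^2(\Omega,\det D\theta\,dx)$ associated with the form
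$$\int_\Omega|D\theta^{-T}\nabla u|^2\det D\theta\,dx,\qquad u\in Y .$$
The norms involved are uniformly equivalent to those of $X$ and $Y$, and the spectra have a positive lower bound. The Lax--Milgram estimate gives
\begin{equation}\label{resolvents}
\|A_\theta^{-1}-A_{\tilde\theta}^{-1}\|_{\mathcal L(X,Y)}\leq C\tau,\qquad \tau:=\|\theta-\tilde\theta\|_{W^{1,\infty}} .
\end{equation}
Define
$$G_\theta g(t)=\int_0^\infty e^{-A_\theta s}g(t-s)\,ds,\qquad \mathcal F_\theta(p)=p-G_\theta F(p).$$
By the usual semigroup estimates, $G_\theta:C_b(X)\to C^{1/4}(Y)$ is bounded uniformly in $\theta$. The complete solutions are the zeros of $\mathcal F_\theta$ in $C_b(Y)$. We omit the index when $\theta=\id$.

\begin{lem}\label{green}
We have
$$\|(G_\theta-G_{\tilde\theta})g\|_{C_b(Y)}\leq C\min\big\{\tau\|g\|_{C^{1/4}(X)},\ \tau^{1/2}\|g\|_{C_b(X)}\big\}.$$
\end{lem}

\begin{proof}
For $Z=X$ or $Z=Y$ we have $\|A_\theta e^{-A_\theta s}\|_{\mathcal L(Z)}\leq Cs^{-1}e^{-cs}$, and
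$$A_\theta G_\theta g(t)=g(t)+\int_0^\infty A_\theta e^{-A_\theta s}\big(g(t-s)-g(t)\big)ds .$$
So $A_\theta G_\theta$ is uniformly bounded from $C^\beta(Z)$ to $C_b(Z)$ for each $\beta\in(0,1)$. Applying this to differences of translates of $g$, we see that it is also bounded from $C^\beta(Z)$ to $C^{\beta/2}(Z)$.

On smooth functions with bounded derivatives, $A_\theta G_\theta=(I+A_\theta^{-1}\partial_t)^{-1}$. Hence
$$G_\theta-G_{\tilde\theta}=(A_\theta G_\theta)(A_\theta^{-1}-A_{\tilde\theta}^{-1})(A_{\tilde\theta}G_{\tilde\theta}).$$
The first bound follows from \eqref{resolvents}, for smooth $g$ and then by mollification in general.

For the second, let $g_\epsilon$ be the mollification of $g$ in time at scale $\epsilon\leq1$. Then
$$\|G_\theta(g-g_\epsilon)\|_{C_b(Y)}\leq C\epsilon^{1/4}\|g\|_{C_b(X)},\qquad \|g_\epsilon\|_{C^{1/4}(X)}\leq C\epsilon^{-1/4}\|g\|_{C_b(X)}.$$
We conclude by taking $\epsilon=\tau^2$.
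\end{proof}

The next lemma makes \eqref{T} uniform. The compactness argument is of the kind used by Sacker and Sell \cite{SaS} and Ma\~n\'e \cite{Ma}.

\begin{lem}\label{onto}
Assume \eqref{T}. There are $\eta,C_0>0$ with the following property. If $p\in C_b(Y)$ and $\|\mathcal F(p)\|\leq\eta$, then for every $k\in C_b(Y)$ there is $v\in C_b(Y)$ with $D\mathcal F(p)v=k$ and $\|v\|\leq C_0\|k\|$.
\end{lem}

\begin{proof}
Define $L$ and $L^*$ as before, now with $V=f'(p)$. They are mutually adjoint in $L^2(\R;X)$, with common domain
$$\mathcal W=H^1(\R;X)\cap L^2(\R;D(A))\subset C_b(Y).$$
Let $|\psi|_n$ be the norm of $\psi$ in $L^2((n,n+1);X)$. We claim that, for small $\eta$,
\begin{equation}\label{apriori}
\sup_n|\psi|_n\leq C\sup_n|L^*\psi|_n\qquad\hbox{for all }\psi\in\mathcal W .
\end{equation}
Otherwise there are $p_l$ and $\psi_l$ with $\mathcal F(p_l)\to0$, $\sup_n|\psi_l|_n=1$ and $\sup_n|L_l^*\psi_l|_n\to0$. After a translation, $|\psi_l|_0\geq1/2$. The functions $GF(p_l)$ are bounded in $C^{1/4}(Y)$. So a subsequence of $p_l$ converges in $X$, locally uniformly in time, to a complete solution $u$. By local parabolic estimates, a subsequence of $\psi_l$ converges in $L^2_{\rm loc}(\R;X)$. Its limit is a nonzero bounded solution of \eqref{adj}, which contradicts \eqref{T}.

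Apply \eqref{apriori} to $e^{-\epsilon|t-n|}\psi$, with $\epsilon>0$ small enough to absorb the commutator. This gives
$$|\psi|_n^2\leq C\sum_le^{-2\epsilon|l-n|}|L^*\psi|_l^2 .$$
Summing over $n$, we get $\|\psi\|_{L^2}\leq C\|L^*\psi\|_{L^2}$. Therefore $L:\mathcal W\to L^2(\R;X)$ has a right inverse whose norm is bounded independently of $p$. For a small fixed $\epsilon'>0$, the same is true of $L-\epsilon'\operatorname{sign}(t-n)$, for every $n$.

Let $g\in C_b(X)$, and let $g_n$ be its product with the characteristic function of $[n,n+1)$. We can solve
$$(L-\epsilon'\operatorname{sign}(t-n))w_n=e^{\epsilon'|t-n|}g_n,\qquad \|w_n\|_{\mathcal W}\leq C\|g\|_{C_b(X)} .$$
Then $w=\sum_ne^{-\epsilon'|t-n|}w_n$ satisfies $Lw=g$ and $\|w\|_{C_b(Y)}\leq C\|g\|_{C_b(X)}$. Thus $w=G(Vw+g)$. The lemma follows on taking $g=Vk$ and $v=k+w$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rate}]
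Let $p$ be a complete solution for $\tilde\theta$. Then $F(p)$ is uniformly bounded in $C^{1/4}(X)$, and Lemma \ref{green} gives
$$\|\mathcal F(p)\|\leq C\delta_0,\qquad \|\mathcal F_\theta(p)\|=\|(G_{\tilde\theta}-G_\theta)F(p)\|\leq C\tau .$$
For small $\delta_0$, Lemma \ref{onto} applies at $p$. Now use the uniform continuity of $F'$ and the second bound of Lemma \ref{green}. They provide $r>0$, independent of $p$, such that for small $\delta_0$
\begin{equation}\label{close}
\|D\mathcal F_\theta(w)-D\mathcal F(p)\|\leq\frac1{2C_0}\qquad\hbox{whenever }\|w-p\|\leq r .
\end{equation}

We apply the iteration of Graves \cite{Gr}. Put $w_0=p$ and $w_{n+1}=w_n+v_n$, where
$$D\mathcal F(p)v_n=-\mathcal F_\theta(w_n),\qquad \|v_n\|\leq C_0\|\mathcal F_\theta(w_n)\| .$$
By \eqref{close}, $\|\mathcal F_\theta(w_{n+1})\|\leq\frac12\|\mathcal F_\theta(w_n)\|$ as long as the iterates remain within $r$ of $p$. They do so if $2C_0C\tau\leq r$, which holds for small $\delta_0$. The limit $w$ is a complete solution for $\theta$, and $\|w-p\|\leq2C_0C\tau$. Exchanging $\theta$ and $\tilde\theta$ proves the statement on complete solutions, and evaluating at $t=0$ gives \eqref{main-est}.

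It remains to verify \eqref{T} for $\theta(\Omega)$. Take $\tilde\theta=\theta$. By \eqref{close}, $D\mathcal F_\theta(p)$ is onto. Let $\psi$ be a bounded solution of the transported adjoint equation along $p$, and choose $v\in C_b(Y)$ with $D\mathcal F_\theta(p)v=G_\theta\psi$. For the scalar product of $L^2(\Omega,\det D\theta\,dx)$ we then have
$$\frac{d}{dt}(v,\psi)=(\psi,\psi).$$
Since $(v,\psi)$ is bounded, $(\psi,\psi)$ is integrable over $\R$. So $(v,\psi)$ tends to zero along sequences $t\to+\infty$ and $t\to-\infty$. The integral of $(\psi,\psi)$ is therefore zero, and $\psi=0$.
\end{proof}

\section{Final Remarks}\label{comments}

\begin{re}
Analyticity is used only in Lemma \ref{nonzero}. For $f\in C^\infty$, the proof shows that outside a meagre set of domains every nontransversal orbit has an adjoint solution for which all the $m_j$ vanish on $\Sigma$. We do not know how to exclude this for a general smooth $f$.
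\end{re}

\begin{re}
The Dirichlet condition makes the potential $f'(u)$ constant on the boundary. This is why the induction closes on the quantities \eqref{moments}. With Neumann conditions, which are those of the thin domains in \cite{HR,AS2}, the potential on the boundary depends on time, and that case is not covered here.
\end{re}

\begin{thebibliography}{99}

\bibitem{An} S. Angenent, \emph{The Morse--Smale property for a semilinear parabolic equation}, J. Differential Equations 62 (1986).

\bibitem{ACT} J. M. Arrieta, A. N. Carvalho, C. R. Takaessu Jr., \emph{Shadowing for infinite dimensional dynamical systems}, arXiv:2502.08315.

\bibitem{AS1} J. M. Arrieta, E. Santamar\'ia, \emph{Estimates on the distance of inertial manifolds}, Discrete Contin. Dyn. Syst. 34 (2014).

\bibitem{AS2} J. M. Arrieta, E. Santamar\'ia, \emph{Distance of attractors for thin domains}, arXiv:1704.05352.

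\bibitem{BdM} L. Boutet de Monvel, \emph{Boundary problems for pseudo-differential operators}, Acta Math. 126 (1971).

\bibitem{BJR} P. Brunovsk\'y, R. Joly, G. Raugel, \emph{Generic transversality of heteroclinic and homoclinic orbits for scalar parabolic equations}, J. Dynam. Differential Equations 34 (2022).

\bibitem{BP} P. Brunovsk\'y, P. Pol\'a\v{c}ik, \emph{The Morse--Smale structure of a generic reaction-diffusion equation in higher space dimension}, J. Differential Equations 135 (1997).

\bibitem{BR} P. Brunovsk\'y, G. Raugel, \emph{Genericity of the Morse--Smale property for damped wave equations}, J. Dynam. Differential Equations 15 (2003).

\bibitem{Gr} L. M. Graves, \emph{Some mapping theorems}, Duke Math. J. 17 (1950).

\bibitem{HMO} J. K. Hale, L. T. Magalh\~aes, W. M. Oliva, \emph{Dynamics in Infinite Dimensions}, 2nd ed., Springer, 2002.

\bibitem{HR} J. K. Hale, G. Raugel, \emph{Reaction-diffusion equation on thin domains}, J. Math. Pures Appl. 71 (1992).

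\bibitem{He1} D. Henry, \emph{Geometric Theory of Semilinear Parabolic Equations}, Lecture Notes in Math. 840, Springer, 1981.

\bibitem{He2} D. Henry, \emph{Some infinite-dimensional Morse--Smale systems defined by parabolic partial differential equations}, J. Differential Equations 59 (1985).

\bibitem{He3} D. Henry, \emph{Perturbation of the Boundary in Boundary-Value Problems of Partial Differential Equations}, Cambridge University Press, 2005.

\bibitem{LM} J.-L. Lions, E. Magenes, \emph{Non-Homogeneous Boundary Value Problems and Applications II}, Springer, 1972.

\bibitem{Ma} R. Ma\~n\'e, \emph{Quasi-Anosov diffeomorphisms and hyperbolic manifolds}, Trans. Amer. Math. Soc. 229 (1977).

\bibitem{Po} P. Pol\'a\v{c}ik, \emph{Transversal and nontransversal intersections of stable and unstable manifolds in reaction diffusion equations on symmetric domains}, Differential Integral Equations 7 (1994).

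\bibitem{RS} J. Robbin, D. Salamon, \emph{The spectral flow and the Maslov index}, Bull. London Math. Soc. 27 (1995).

\bibitem{SaS} R. J. Sacker, G. R. Sell, \emph{Existence of dichotomies and invariant splittings for linear differential systems I}, J. Differential Equations 15 (1974).

\bibitem{SS} J.-C. Saut, B. Scheurer, \emph{Unique continuation for some evolution equations}, J. Differential Equations 66 (1987).

\bibitem{ST} J.-C. Saut, R. Temam, \emph{Generic properties of nonlinear boundary value problems}, Comm. Partial Differential Equations 4 (1979).

\bibitem{Ta} M. E. Taylor, \emph{Partial Differential Equations II}, Springer, 1996.

\end{thebibliography}

\end{document}
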